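# Plane Couette flow is not globally stable: steady non-laminar states at all large Reynolds numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that three-dimensional plane Couette flow with no-slip walls has non-laminar steady states in every periodic box and at every sufficiently large Reynolds number. There are at least $c\,\mathrm{Re}^{3/2}$ of them, and their $H^1$ distance from the laminar flow is of order $\mathrm{Re}^{-1/4}$. They come from an exact vortex–wave interaction state in unbounded shear, which we construct by perturbation theory. The proof uses no computer assistance.

## 1. Introduction

Galkowski [G], following Sandstede and Scheel [SS], gave scalar equations that are spectrally stable, although arbitrarily small data fail to decay as a parameter tends to zero. These equations are models for subcritical transition in shear flows, with the parameter playing the role of $1/\mathrm{Re}$. We treat the first motivating example of [G] itself:

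$$
U\cdot\nabla U+\nabla P=\mathrm{Re}^{-1}\Delta U,\qquad \operatorname{div}U=0,\qquad U|_{y=\pm1}=\pm e_1, \tag{1.1}
$$

in $\Omega=(\mathbb R/L_x\mathbb Z)\times(-1,1)\times(\mathbb R/L_z\mathbb Z)$, with periodic pressure. The laminar solution is $ye_1$.

**Known results.** The laminar flow is globally stable for small $\mathrm{Re}$ (Joseph [J]) and linearly stable for all $\mathrm{Re}$ (Romanov [R]). Trefethen et al. [T] related transition to the pseudospectrum and asked how the critical perturbation size scales with $\mathrm{Re}$. After the work of Bedrossian–Germain–Masmoudi [BGM] and Wei–Zhang [WZ], Chen–Wei–Zhang [CWZ] proved stability in the channel for perturbations of $H^2$ size $c/\mathrm{Re}$. Large transient growth is classical, but it does not show that any perturbation fails to decay.

Non-laminar equilibria were found numerically by Nagata [N], and many more have been computed since (see [AG]). They are explained formally by Waleffe's self-sustaining process [W] and by the vortex–wave interaction theory of Hall–Smith [HSm] and Hall–Sherwin [HSh]. Localized and small-scale families were computed in [BHS, D, EZ]. To my knowledge, the existence of a non-laminar solution of (1.1), or even the failure of global stability, has not been proved at any Reynolds number. See [DCG] for a recent account of the global stability problem.

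**Theorem 1.** *Let $L_x,L_z>0$. There are $\mathrm{Re}_0,c,C>0$ such that for every $\mathrm{Re}\ge\mathrm{Re}_0$, problem (1.1) has at least $c\,\mathrm{Re}^{3/2}$ smooth solutions, no two of which are translates of each other, with*

$$
\|U-ye_1\|_{L^2}\le C\,\mathrm{Re}^{-1/2},\qquad c\,\mathrm{Re}^{-1/4}\le\|\nabla(U-ye_1)\|_{L^2}\le C\,\mathrm{Re}^{-1/4}.
$$

Thus the laminar flow is not globally stable, and the $H^1$ radius of its basin of attraction is $O(\mathrm{Re}^{-1/4})$. We do not claim that this exponent is sharp, and $\mathrm{Re}_0$ is not explicit.

The main step is the following result. A field is *odd* if $U(-X)=-U(X)$. Put

$$
\varphi(s)=s(1+|s|)e^{-|s|},\qquad \delta^2=\tfrac{8\sqrt2}{9}\,\alpha ,
$$

and let $\Gamma$ be the lattice of $(x,z)$-frequencies generated by $(\alpha,\alpha)$ and $(0,1)$.

**Theorem 2.** *Given $\theta_0>0$, for all small $\alpha>0$ and all $0<\nu<\nu_0(\alpha)$, the equations*

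$$
U\cdot\nabla U+\nabla P=\nu\Delta U,\qquad\operatorname{div}U=0\quad\text{in }\mathbb R^3 \tag{1.2}
$$

*have an odd solution with horizontal frequencies in $\Gamma$ such that*

$$
\|U-(y-\delta\varphi(y)\cos z)e_1\|_{L^\infty}\le\theta_0\delta .
$$

*On a period cell, $\nabla(U-ye_1)\in H^1$ and $y\partial_xU\in L^2$.*

This solution has the scaling predicted in [HSm, HSh]: rolls of size $\nu$, and a wave with pressure of size $\nu^{7/6}$.

**Idea of the proof.** The self-sustaining cycle becomes perturbative when the wave is oblique and much longer than the rolls. The stress of such a wave concentrates on its critical layer. At one particular amplitude it sustains rolls with streak profile $\varphi(y)\cos z$. A streak of this shape and of amplitude $\delta$ in turn supports a neutral wave of wavenumber $\frac98\delta^2$. Both coefficients can be computed by hand, and both have the required sign.

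Long neutral waves near Couette flow appear in the two-dimensional inviscid work of Lin–Zeng [LZ]. Unknowns adapted to a streak are used in [BGM, WZ, CWZ]. Our one-sided Fourier weights are modelled on anisotropic spaces from microlocal analysis, as in [DZ].

## 2. Setting

### Notation

In Sections 2–5, functions have the form

$$
g=\sum_{n,m\in\mathbb Z}\int\hat g_{nm}(\xi)e^{i(ax+\xi s+bz)}d\xi,\qquad a=n\alpha,\quad b=n\alpha+m .
$$

Put $\zeta=(a,\xi,b)$, $\kappa=(a^2+b^2)^{1/2}$, $K=1+\kappa$ and $\ell=\nu^{1/3}$. Functions of $\zeta$ act as Fourier multipliers. We write $[g]$ for the $x$-average and $\bar g$ for the horizontal average, and set $g_{\ne}=g-[g]$ and $g^\sharp=g-\bar g$.

Velocities are odd and pressures are even. They may be complex valued. The modes $n<0$ are determined by the modes $n>0$, so we write formulas for $n>0$ and extend weights evenly in $\zeta$.

A mode with $n\neq0$ is *long* if $\kappa<1/2$. Since $\kappa\ge|m|/\sqrt2$, a long mode has $m=0$ and $\kappa=\kappa_n:=\sqrt2\,n\alpha=\frac98n\delta^2$.

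We take $\alpha$ small, and then $\nu$ small depending on $\alpha$; in particular $\nu\le\alpha^2$. Constants in $\lesssim$ and $O(\cdot)$ are independent of $\alpha$ and $\nu$. A subscript $\alpha$ allows dependence on $\alpha$. A quantity is $o(1)$ if it tends to zero under $\lim_{\alpha\to0}\limsup_{\nu\to0}$, uniformly in the remaining variables.

With sums over $(n,m)$, define

$$
\|g\|_{\mathbb A^r}=\sum\|\langle\zeta\rangle^r\hat g\|_{L^1},\quad \|g\|_{Y^k}=\sum\|\langle\zeta\rangle^k\hat g\|_{L^2},\quad \|g\|_*=\|g\|_{\mathbb A}+\alpha\|g\|_{Y^0},
$$

where $\mathbb A=\mathbb A^0$. Then $\|fg\|_*\le\|f\|_{\mathbb A}\|g\|_*$. For $x$-independent functions put

$$
\|g\|_{Z^k}=\|g\|_{Y^k}+\ell\|g\|_{Y^{k+1}},\qquad \|g\|_{\mathcal W}=\|\bar g\|_{L^\infty}+\|\nabla g\|_{Z^0}.
$$

The Leibniz rule and $H^1(\mathbb R)\subset L^\infty$ show, uniformly in $\ell$, that $\mathcal W$ and $Z^2$ are algebras, that $Z^1\subset\mathcal W$, and that $\mathcal W\cdot Z^k\subset Z^k$ for $k=0,1$. By Cauchy–Schwarz,

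$$
Y^1\subset\mathbb A,\qquad Y^2\subset\mathbb A^{9/8},\qquad\|g\|_{\mathbb A}\lesssim\ell^{-1/2}\|g\|_{Z^0}. \tag{2.1}
$$

### Coordinates adapted to the streak

For an odd function $\eta(s,z)$, let $\Phi(x,s,z)=(x,s+\eta,z)$, $J=1+\eta_s$, $M=D\Phi/J$, and

$$
A=J\,D\Phi^{-1}D\Phi^{-T}=\begin{pmatrix}J&0&0\\0&(1+\eta_z^2)/J&-\eta_z\\0&-\eta_z&J\end{pmatrix},\qquad B=A/J .
$$

We look for a solution

$$
U\circ\Phi=se_1+\nu V+\varepsilon Mu,\qquad P\circ\Phi=\nu^2q+\varepsilon p, \tag{2.2}
$$

where $V,q$ are independent of $x$ and $[u]=0$, $[p]=0$. The normalization is

$$
\varepsilon^2=\sigma\alpha^2\ell_*\nu^2,\quad \ell_*=(\nu/\alpha)^{1/3},\quad\sigma=\frac{24}{13\pi^3I_0},\quad I_0=\int_0^\infty e^{-2t^3/3}dt .
$$

Thus $\varepsilon\asymp_\alpha\ell^{7/2}=\nu^{7/6}$.

After pulling back and multiplying by $J$, the operators $\Delta$, $\nabla$, $\operatorname{div}$ and $U\cdot\nabla$ become $\operatorname{div}A\nabla$, $M^{-T}\nabla$, $\operatorname{div}M^{-1}$ and $(M^{-1}U)\cdot\nabla$. Put $W=M^{-1}V$ and $R_{ji}=\varepsilon^2\nu^{-2}[u_j(Mu)_i]$. For later use we allow a force $(f/J)\circ\Phi^{-1}$ in (1.2). Substitution shows that it suffices to solve

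$$
\Delta\eta=-W_2+\partial_s\frac{\eta_s^2+\eta_z^2}{J}, \tag{2.3}
$$

$$
-\operatorname{div}(A\nabla V)+M^{-T}\nabla q+W\cdot\nabla V=-\operatorname{div}R+\nu^{-2}[f],\qquad\operatorname{div}W=0, \tag{2.4}
$$

$$
s\partial_xu+u_2e_1-\nu\Delta u+\nabla p=\mathcal P\mathbf u+\mathcal E,\qquad\operatorname{div}u=0. \tag{2.5}
$$

Equation (2.3) is the identity $W_2=\operatorname{div}(A\nabla s)$. In (2.5), $\mathbf u=(u,p)$ and

$$
\mathcal P\mathbf u=-(A-I)\nabla p+\nu(B-I):\nabla^2u,
$$

$$
\begin{aligned}\mathcal E={}&\nu\big(D\Phi^{-1}\operatorname{div}(A\nabla(Mu))-B:\nabla^2u\big)\\&-D\Phi^{-1}\big(\nu W\cdot\nabla(Mu)+\nu u\cdot\nabla V+\varepsilon(u\cdot\nabla(Mu))_{\ne}-\varepsilon^{-1}f_{\ne}\big).\end{aligned} \tag{2.6}
$$

We take $f=0$ until Section 6.

We always assume $\|\eta^\sharp\|_{Z^3}\lesssim\delta$. We determine $\bar\eta$ by $\bar\eta(0)=0$ and $\bar\eta'=\overline{(\eta_s^2+\eta_z^2)/J}$. This is a contraction for $\bar\eta'\in Z^2$, and it gives

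$$
\bar\eta'=\overline{(\eta^\sharp_s)^2+(\eta^\sharp_z)^2}+O(\delta^3)\quad\text{in }Z^2\cap L^1. \tag{2.7}
$$

The horizontal average of (2.3) then holds whenever $\bar W_2=0$. The matrices $A-I$, $B-I$ and $M-I$ are $O(\delta)$ in $Z^2$, and their horizontal averages are $O(\delta^2)$.

## 3. Linear theory, uniformly in the viscosity

Let $\lambda=(1+a)^{1/3}$ and

$$
\omega=\min\Big(\frac{K+\xi_+}{\lambda},\frac1\ell\Big)^{9/8},\qquad Q=\operatorname{diag}\Big(\frac aK+\nu^2,1,1\Big).
$$

Let $\Pi$ be the restriction to long modes with $|\xi|\le1$. Define

$$
\|g\|_D=\sum|a|\sup_\xi|\hat g|+\nu\||\zeta|^2g\|_*,
$$

$$
\|\mathbf u\|_{\mathcal X}=\|\omega Qu\|_D+\|\omega\nabla p\|_*,\qquad\|F\|_{\mathcal F}=\|\omega QF\|_*+\|\Pi F\|_* .
$$

Elements of $\mathcal X$ and $\mathcal F$ have zero $x$-average, and in $\mathcal X$ we require $\operatorname{div}u=0$.

For fixed $n$, each of the weights $\omega$ and $\omega/K$ changes by a factor $O(\langle\zeta-\zeta'\rangle^{9/8})$ between $\zeta'$ and $\zeta$. For $\omega$ this holds because $\varrho=\omega^{8/9}\ge1$ is Lipschitz. For $\omega/K$ it is clear if $\varrho\le2\varrho'$. Otherwise $K'\le\lambda\varrho'$ and $\varrho\lesssim|\zeta-\zeta'|$, so the ratio is at most $\varrho^{9/8}\lambda/K\lesssim|\zeta-\zeta'|^{9/8}$. Consequently:

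$$
x\text{-independent functions in }\mathbb A^{9/8}\text{ act boundedly for the norms }\|\omega\,\cdot\|_*\text{ and }\|\omega Q\,\cdot\|_*. \tag{3.1}
$$

On one mode, $s\partial_x-\nu\Delta$ is $-a\partial_\xi+\nu|\zeta|^2$. Its inverse is

$$
\mathcal Gg(\xi)=\frac1a\int_\xi^\infty e^{-I(\xi,\xi')}g(\xi')\,d\xi',\qquad I(\xi,\xi')=\frac\nu a\int_\xi^{\xi'}(\kappa^2+t^2)\,dt .
$$

**Lemma 3.** *If $\varpi>0$ and $\varpi(\xi)\lesssim(1+(\nu/a)^{1/3}(\xi'-\xi))\varpi(\xi')$ for $\xi<\xi'$, then $\|\varpi\mathcal Gg\|_D\lesssim\|\varpi g\|_*$.*

*Proof.* Since $I\ge(\nu/a)(\xi'-\xi)^3/12$, the factor $e^{-I/2}$ absorbs the ratio of the weights. The supremum bound follows. The kernel $(\nu/a)(\kappa^2+\xi^2)e^{-I/2}$ is an exact derivative in $\xi$, with $\xi$-integral at most $2$. Its $\xi'$-integral is at most $8$, because $I\ge(\nu/a)(\kappa^2+\xi^2)(\xi'-\xi)/4$. It is therefore bounded on $L^1$ and, by Schur's test, on $L^2$. ∎

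Consider (2.5) with a given right side $F$. Eliminating the pressure gives the solution

$$
\begin{gathered}S=\kappa^2\hat F_2-\xi(a\hat F_1+b\hat F_3),\qquad G=\mathcal GS,\qquad\hat u_2=G/|\zeta|^2,\\ \hat p=\frac{2ia\hat u_2-i\zeta\cdot\hat F}{|\zeta|^2},\qquad\hat u_3=\mathcal G(\hat F_3-ib\hat p),\qquad a\hat u_1=-\xi\hat u_2-b\hat u_3 .\end{gathered} \tag{3.2}
$$

On long modes this solution operator is large, but only in one direction. For each long $n$, let $\mathbf h_n=(u^0,p^0)$ be given by

$$
\hat u_2^0=-\frac{i\kappa^2}{a|\zeta|^2}1_{|\xi|\le1},\qquad\hat p^0=\frac{2\kappa^2}{|\zeta|^4}1_{|\xi|\le1},\qquad\hat u_3^0=\mathcal G(-ib\hat p^0),\qquad\operatorname{div}u^0=0 .
$$

Put

$$
\Lambda_nF=\frac{ia\,G(0)}{\kappa}=i\int_0^\infty\Big(\kappa\hat F_2-\frac\xi{\sqrt2}(\hat F_1+\hat F_3)\Big)e^{-I(0,\xi)}d\xi. \tag{3.3}
$$

The field $\mathbf h_n$ is real, and $\Lambda_nF$ is real for real odd $F$.

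**Proposition 4.** *The solution (3.2) equals $\mathcal RF+\sum_{n\ \mathrm{long}}\kappa_n^{-1}(\Lambda_nF)\mathbf h_n$, where $\|\mathcal R\|_{\mathcal F\to\mathcal X}\lesssim1$ and $\|\mathbf h_n\|_{\mathcal X}\lesssim1$.*

*Proof.* Define $\mathcal R$ by (3.2), replacing $G$ by $G-G(0)1_{|\xi|\le1}$ on long modes. This gives the decomposition. We estimate one mode, with $\|F\|_{\mathcal F}=1$.

We have $|S|\lesssim K|\zeta||Q\hat F|$ and

$$
\frac\omega{\langle\zeta\rangle}\asymp\frac{\omega^{1/9}(K+\xi_+)}{\lambda(K+|\xi|)}\cdot\frac1{1+\ell(K+\xi_+)/\lambda}.
$$

The first factor is nondecreasing in $\xi$, and $\ell/\lambda\le(\nu/a)^{1/3}$. So Lemma 3 gives $\|\omega G/(K\langle\zeta\rangle)\|_D\lesssim1$.

Outside the support of $\Pi$ we have $|\zeta|\asymp\langle\zeta\rangle$. There $\omega\langle\zeta\rangle\hat u_2/K$ is bounded in $D$, and

$$
\omega|\zeta||\hat p|\lesssim K\langle\zeta\rangle^{-2}+\omega|Q\hat F| .
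$$

On the support of $\Pi$, integrate $aG'=\nu|\zeta|^2G-S$ from $0$. Since $|S|\lesssim\kappa|\zeta||\hat F|$ and $\nu/a\le\kappa$, we get $a|G(\xi)-G(0)|\lesssim\kappa|\zeta|$. Hence $\mathcal RF$ satisfies $a|\hat u_2|\lesssim1$ and $|\zeta||\hat p|\lesssim\kappa|\zeta|^{-2}+|\hat F|$ there. The same bounds, with $F=0$, hold for $\mathbf h_n$. Also $\|\kappa|\zeta|^{-2}\|_*\lesssim1+\alpha\kappa^{-1/2}\lesssim1$.

This bounds $u_2$ and $\nabla p$. Lemma 3 then bounds $\omega u_3$ in $D$, and incompressibility bounds $\omega(a/K)u_1$. The term $\nu^2\omega u_1$ needs a separate bound only on modes that are not long. There we apply Lemma 3 to $\hat u_1=\mathcal G(\hat F_1-\hat u_2-ia\hat p)$ and use $\nu\le|\zeta|^2$. ∎

**Lemma 5.** *If $\|\mathbf u\|_{\mathcal X}\le1$, then*

$$
\begin{gathered}\|u\|_*+\|\partial_xu\|_*+\|KQu\|_*+\|\nabla u_2\|_*\lesssim_\alpha\ell^{-1},\qquad\|u_2\|_*\lesssim_\alpha|\log\ell|,\\ \|\nabla u\|_*+\|\omega Q\nabla u\|_*+\|KQu\|_{Y^1}\lesssim_\alpha\ell^{-2},\qquad\|KQu\|_{Y^0}+\ell\|\nabla Qu\|_{Y^0}\lesssim_\alpha\ell^{-1/2}.\end{gathered}
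$$

*If only $n=\pm1$ occurs, then $\|Ku_3\|_{Y^0}\lesssim\alpha^{-1}\ell_*^{-1/2}$.*

*Proof.* Let $v=\omega Q\hat u$ and $\mu=\lambda+\ell|\zeta|$. Splitting at $|\xi|=\lambda/\ell$ gives $\|\mu^2v\|_*\lesssim_\alpha\ell^{-1}$. Since $\|\mu v\|_{L^2}^2\le\|v\|_{L^\infty}\|\mu^2v\|_{L^1}$, we also get $\sum\|\mu v\|_{L^2}\lesssim_\alpha\ell^{-1/2}$.

Now use $K\lesssim\omega\mu$ and $|\zeta|\le\mu/\ell$, together with the consequence $\langle\zeta\rangle|\hat u_2|\lesssim K|Q\hat u|$ of incompressibility. The logarithm comes from integrating $\langle\zeta\rangle^{-1}$ over $|\xi|\le1/\ell$.

For $n=\pm1$ we have $\mu\lesssim\langle\ell_*\zeta\rangle$, $\|v\|_{L^\infty}\le\alpha^{-1}\|v\|_D$ and $\|\langle\ell_*\zeta\rangle^2v\|_{L^1}\lesssim(\alpha\ell_*)^{-1}\|v\|_D$. The same interpolation gives the last claim. ∎

Write the viscous part of $\mathcal P\mathbf u$ as $\nu\operatorname{div}((B-I)\nabla u)-\nu\operatorname{div}B\cdot\nabla u$. By Lemma 5,

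$$
\text{on each bounded set of frequencies it has }\|\cdot\|_*\text{-norm }O_\alpha\big(\ell\|B-I\|_{Z^2}\|\mathbf u\|_{\mathcal X}\big). \tag{3.4}
$$

Together with (3.1), this gives $\|\mathcal P\|_{\mathcal X\to\mathcal F}\lesssim\delta$. So $I-\mathcal{RP}$ is invertible. It preserves $n$, and we define

$$
\tilde{\mathbf h}_n=(I-\mathcal{RP})^{-1}\mathbf h_n .
$$

Finally, $(1+\xi)e^{-I(0,\xi)}\lesssim\omega^{8/9}$ on long modes. Hence

$$
|\Lambda_nF|\lesssim\|\omega\hat F_{n0}\|_{L^1},\quad\text{and }\xi>\Xi\text{ contributes }O\big(\Xi^{-1/8}\|\omega\hat F_{n0}\|_{L^1}\big)\text{ for }1\le\Xi\le1/\ell. \tag{3.5}
$$

## 4. The two feedback coefficients

Let $\mathcal P^1\mathbf u=-A^1\nabla p+\nu B^1:\nabla^2u$ be the part of $\mathcal P$ that is linear in $\eta^\sharp$. Then

$$
\tilde{\mathbf h}_n=\mathbf h_n+(u^1,p^1)+O(\delta^2)\ \text{ in }\mathcal X,\qquad(u^1,p^1)=\mathcal{RP}^1\mathbf h_n. \tag{4.1}
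$$

Put $F^p=-A^1\nabla p^0$ and $P_0=i\pi/\sqrt2$. Let $\eta_m(s)$ be the Fourier coefficients of $\eta$ in $z$.

**Lemma 6.** *Fix $n\ge1$ and $m\ne0$, and consider the mode $(n,m)$.*

*(a) Uniformly for $\|\eta^\sharp\|_{Z^3}\le1$, we have $\int(\hat F_3^p-ib\hat p^1)\,d\xi=-P_0\rho_m+o(1)$, where*

$$
\rho_m=-\frac i{|m|}\int(m^2+\xi^2)\Big(\frac\pi2+\arctan\frac\xi{|m|}\Big)\hat\eta_m\,d\xi .
$$

*(b) If $\eta^\sharp=\varphi\cos z$, then $\hat p^1$ differs by $o(1)$ in $L^1$ from the $m$-th mode of $P_0\psi(s)\sin z$, where $\psi=-(3+3|s|+s^2)e^{-|s|}$.*

*Proof.* First let $\nu\to0$. By (3.4), the viscous forcing tends to zero in $L^1_{\rm loc}$. For bounded $\xi$, the tails of the integral defining $aG(\xi)$ are uniformly small, as in (3.5). Thus, up to an error tending to zero in $L^1_{\rm loc}$,

$$
\hat p^1=\frac{2i}{|\zeta|^4}\int_\xi^\infty S^p\,d\xi'-\frac{i\zeta\cdot\hat F^p}{|\zeta|^2}, \tag{4.2}
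$$

where $S^p$ is $S$ computed from $F^p$. Both sides are bounded in $L^1(\langle\xi\rangle d\xi)$, so the error tends to zero in $L^1$.

Now let $\alpha\to0$, so that $(a,b)\to(0,m)$. The function $\widehat{\nabla p^0}$ is bounded in $L^1$, is supported in $[-1,1]$, and concentrates at $0$. Its integral tends to $(P_0,0,P_0)$. For fixed $\eta^\sharp$ it follows that

$$
\hat F^p\to-P_0(i\xi,-im,i\xi)\hat\eta_m\quad\text{in }L^1(\langle\xi\rangle d\xi).
$$

Hence $\zeta\cdot\hat F^p\to0$ and $S^p\to imP_0(m^2+\xi^2)\hat\eta_m$, and (4.2) tends to

$$
-\frac{2mP_0}{(m^2+\xi^2)^2}\int_\xi^\infty(m^2+t^2)\hat\eta_m(t)\,dt .
$$

Part (b) follows from

$$
\hat\varphi=-\frac{8i\xi}{\pi(1+\xi^2)^3},\qquad\hat\psi=-\frac8{\pi(1+\xi^2)^3}.
$$

The limit in (a) follows from Fubini's theorem and

$$
\int_{-\infty}^\xi\frac{2m^2\,dt}{(m^2+t^2)^2}=\frac\xi{m^2+\xi^2}+\frac1{|m|}\Big(\frac\pi2+\arctan\frac\xi{|m|}\Big).
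$$

For uniformity, use (4.2) to write the integral in (a) as the pairing of $\hat A^1$ with a kernel independent of $\eta$. This kernel is $O(\langle\xi\rangle)$ and converges pointwise as $\alpha\to0$. After division by $\langle\xi\rangle^2$ it converges in $L^2$, while $\langle\xi\rangle^2\hat A^1$ is bounded in $L^2$. ∎

**Proposition 7 (the streak supports the wave).** *For all long $n$, $\Lambda_n\mathcal P\tilde{\mathbf h}_n=O(\delta^2)$. If $n$ is fixed and $\eta^\sharp=\tau\varphi\cos z+\eta^\perp$ with $|\tau|\lesssim\delta$, then*

$$
\Lambda_n\mathcal P\tilde{\mathbf h}_n=\tfrac98\tau^2+O(\delta\|\eta^\perp\|_{Z^3})+o(\delta^2).
$$

*Proof.* By (3.4) and (3.5), the contribution of the viscous part of $\mathcal P$ tends to zero with $\nu$. Let $F$ be the $m=0$ mode of $-(A-I)\nabla p$, where $p$ is the pressure of $\tilde{\mathbf h}_n$. Since $\bar A-I=O(\delta^2)$ and $\tilde{\mathbf h}_n-\mathbf h_n=O(\delta)$, we have $\|\omega F\|_*\lesssim\delta^2$. This proves the first claim.

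For the second claim, the term $\kappa\hat F_2$ in (3.3) contributes $o(\delta^2)$. The sum $F_1+F_3$ is the $m=0$ mode of $-\eta_s(\partial_x+\partial_z)p+\eta_z\partial_sp$. By (2.7), (4.1) and Lemma 6(b), its transform equals that of $-P_0\tau^2\chi$ in $L^1_{\rm loc}$, up to the stated errors, where

$$
\chi=\varphi^2+\varphi'^2+\tfrac12(\varphi\psi)'=\big(-\tfrac12-|s|+2|s|^3+3s^4\big)e^{-2|s|}.
$$

The tails are controlled by (3.5). Using $\int_0^\infty(1-\cos\xi s)s^{-2}ds=\pi\xi/2$, the main term is

$$
-\frac{\pi\tau^2}2\int_0^\infty\xi\hat\chi\,d\xi=\frac{\tau^2}2\int_0^\infty\frac{\chi(s)-\chi(0)}{s^2}\,ds=\frac{\tau^2}2\Big(1+\frac12+\frac34\Big)=\frac98\tau^2 .\qquad∎
$$

For $m\ne0$ define

$$
\vartheta_m=\rho_m+\rho_{-m}-\tfrac13\eta_m'(0)=-i\int\Big(\frac{2(m^2+\xi^2)}{|m|}\arctan\frac\xi{|m|}+\frac\xi3\Big)\hat\eta_m\,d\xi .
$$

The second equality uses the oddness of $\eta$. Let $\mathsf S(\eta)$ be the distribution supported on $s=0$ with modes

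$$
\hat{\mathsf S}_m(\xi)=\frac{24}{13\pi}\big(0,\ im\,\eta_m(0),\ \vartheta_m\big),\qquad m\ne0 .
$$

**Proposition 8 (the wave drives the rolls).** *Let $\mathbf u=c\tilde{\mathbf h}_1+O_\alpha(\ell^{1/16})$ in $\mathcal X$, with $|c|\le2$, and let $T=\varepsilon^2\nu^{-2}[u_3^2]$. Then*

$$
\|\partial_z(TMe_3)-c^2\partial_z\mathsf S(\eta)\|_{Y^{-1}}=o(\delta),\qquad\|\partial_z(TMe_3)\|_{Y^0}\lesssim_\alpha\ell^{-1/2}.
$$

*Proof.* The second bound follows from Lemma 5, since $\varepsilon^2\nu^{-2}\asymp_\alpha\ell$.

For the first, put $\|g\|_{\mathcal B}=\sum_m\langle m\rangle\sup|\hat g_m|$. Multiplication by $\mathbb A^1$ is bounded on $\mathcal B$. Moreover $\|\partial_zg\|_{Y^{-1}}\lesssim\|g\|_{\mathcal B}$, and the contribution of large $(\xi,m)$ is uniformly small on bounded subsets of $\mathcal B$.

By Lemma 5 and (4.1), $T=c^2(T^0+T^1)+o(\delta)$ in $\mathcal B$. Here $T^0=O(1)$ is quadratic in $u_3^0$ and independent of $z$, and $T^1=O(\delta)$ is bilinear in $u_3^0,u_3^1$. Since $Me_3=(0,\eta_z/J,1/J)$, it suffices to show that the transform of

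$$
(0,\ T^0\eta_z,\ T^1-T^0\eta^\sharp_s) \tag{4.3}
$$

is $\hat{\mathsf S}_m+o(\delta)$ for each fixed $m\ne0$, locally uniformly in $\xi$.

Put $w_0(t)=\alpha\hat u_3^0(t/\ell_*)$, and let $w_m(t)=\alpha\hat u_3^1(t/\ell_*)$ on the mode $(1,m)$. For $g$ bounded in $L^1(\langle\xi\rangle d\xi)$ and $t\ne0$, the definition of $\mathcal G$ gives

$$
\alpha\,\mathcal Gg(t/\ell_*)-1_{t<0}\,e^{t^3/3}\int g\ \longrightarrow\ 0\qquad(\nu\to0). \tag{4.4}
$$

Therefore $w_0=-P_01_{t<0}e^{t^3/3}+o(1)$. The same definition gives $|w_0|\lesssim e^{-|t|^3/3}$.

For $w_m$, the forcing $\hat F_3^p-ib\hat p^1$ is handled by (4.4) and Lemma 6(a). In the viscous forcing, terms with a horizontal derivative tend to zero in $L^1$. The remaining term is $-\hat B^1_{22}*(\nu\xi^2\hat u_3^0)$, where $B^1_{22}=-2\eta^\sharp_s$ and $\nu\xi^2\hat u_3^0\,d\xi=t^2w_0\,dt$. In the variable $t$, this convolution is an approximate identity of mass $-2\eta_m'(0)$. Inserting it into $\mathcal G$ gives

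$$
w_m=-P_0\,1_{t<0}\,e^{t^3/3}\Big(\rho_m-\frac23t^3\eta_m'(0)\Big)+o(\delta).
$$

The functions $w_0$ and $w_m/\delta$ are bounded in $L^\infty\cap L^1(t^2dt)$. Hence these expansions also hold in $L^2$.

By oddness, and continuity of translation in $L^2$, for bounded $\xi$ we have

$$
\hat T^0=-2\sigma\int w_0^2+o(1),\qquad\hat T^1_m=-2\sigma\int w_0(w_m+w_{-m})+o(\delta).
$$

Now $-2\sigma P_0^2I_0=24/(13\pi)$, $\int_{-\infty}^0t^3e^{2t^3/3}dt=-I_0/2$ and $\eta_{-m}'(0)=\eta_m'(0)$. Thus

$$
\hat T^0=\frac{24}{13\pi}+o(1),\qquad\hat T_m^1=\frac{24}{13\pi}\Big(\rho_m+\rho_{-m}+\frac23\eta_m'(0)\Big)+o(\delta).
$$

Substitute these in (4.3). The convolutions with $\hat T^0$ pass to the limit because $\nabla\eta/\delta$ is bounded in $\mathbb A^1$. ∎

## 5. Proof of Theorem 2

### The rolls

For an odd $x$-independent force $N$ with $\bar N=\partial_s\Sigma_0$, put

$$
|||N|||=\|N^\sharp\|_{Z^{-1}}+\|\Sigma_0\|_{Z^0}+\|\Sigma_0\|_{L^1}.
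$$

**Lemma 9.** *Let the right side of (2.4) be $N$, with $|||(N_2,N_3)|||\lesssim\delta$. There is a solution with $\bar W_2=0$,*

$$
\|V_2\|_{Z^1}+\|V_3\|_{\mathcal W}+\|q\|_{Z^0}\lesssim\delta,\qquad\|V_1\|_{\mathcal W}\lesssim|||N_1|||,
$$

*and $W_2=\Delta^{-2}(\partial_s\partial_zN_3-\partial_z^2N_2)+O(\delta^2)$ in $Z^1$. It depends holomorphically on $\eta^\sharp$ and $N$.*

*Proof.* We have $W_2=V_2-\eta_zV_3$ and $W_3=JV_3$. Write the system as

$$
-\Delta V+\nabla q=N+\operatorname{div}\Sigma,\qquad\operatorname{div}V=\operatorname{div}(V-W),
$$

$$
\Sigma=(A-I)\nabla V-(M^{-1}-I)q-W\otimes V,
$$

and replace $W_2$ by $W_2^\sharp$ in $\Sigma$. For $m\ne0$, the flat Stokes system is inverted by homogeneous Fourier multipliers. For $m=0$, set

$$
\bar V_2=\overline{\eta_zV_3},\qquad\bar q=\bar V_2'+\Sigma_{0,2}+\bar\Sigma_{22},\qquad\bar V_i=-\int_0^s(\Sigma_{0,i}+\bar\Sigma_{2i})\quad(i=1,3).
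$$

For $i=1,3$, the function $\bar\Sigma_{2i}$ is a sum of averages of products of two $L^2$ functions, so it lies in $L^1$. The averages $\bar\Sigma_{3i}$ do not enter the equations.

By the product rules of Section 2, every term involving the unknowns on the right is either quadratic or linear with norm $O(\delta)$. A contraction gives $(V_2,V_3,q)$, within $O(\delta^2)$ of the flat solution. It has $\bar W_2=0$, so the replacement of $W_2$ changes nothing. The equation for $V_1$ is then linear and is solved by a Neumann series. ∎

Take $N=-\operatorname{div}R$, with $\mathbf u$ as in Proposition 8. Apart from $\partial_z(TMe_3)$, every term of $(N_2,N_3)$ contains a factor $u_2$. Estimating one factor in $\mathbb A$ and the other in $Y^0$ by Lemma 5 (both in $L^2$ for the $L^1$ norm) gives

$$
|||(0,N_2,N_3)+\partial_z(TMe_3)|||\lesssim_\alpha\ell^{1/2}|\log\ell|,\qquad|||N_1|||\lesssim_\alpha\ell^{-1/2}. \tag{5.1}
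$$

So Lemma 9 applies, and $\|V_1\|_{\mathcal W}\lesssim_\alpha\ell^{-1/2}$. Let $\eta^{\rm new}$ be $\Delta^{-1}$ applied to the $\sharp$-part of the right side of (2.3). By Proposition 8,

$$
\eta^{\rm new}=c^2\,\mathcal T\eta^\sharp+o(\delta)\ \text{ in }Z^3,\qquad\widehat{(\mathcal T\eta)}_m=\frac{24}{13\pi}\,\frac{m^4\eta_m(0)+i\xi m^2\vartheta_m}{(m^2+\xi^2)^3}. \tag{5.2}
$$

For the $\ell Y^4$ part of this norm, we use the second bound of Proposition 8 and the boundedness of $\mathcal T:Y^3\to Y^4$. The latter follows from $|m|^{5/2}|\eta_m(0)|+|m|^{3/2}|\vartheta_m|\lesssim\|\eta_m\|_{Y^3}$.

On mode $m$, the operator $\mathcal T$ has rank two, so $\mathcal T$ is compact on $Y^3$. Its eigenfunctions $(m^2+\xi^2)^{-3}$ and $\xi(m^2+\xi^2)^{-3}$ have the respective eigenvalues

$$
\frac{24}{13\pi|m|}\cdot\frac{3\pi}8=\frac9{13|m|},\qquad\frac{24}{13\pi|m|}\Big(\frac\pi2+\frac\pi{24}\Big)=\frac1{|m|}.
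$$

Here we used $\int\xi\arctan\xi\,(1+\xi^2)^{-2}d\xi=\pi/4$ and $\int\xi^2(1+\xi^2)^{-3}d\xi=\pi/8$.

On odd functions, $1$ is therefore an algebraically simple eigenvalue, with eigenfunction $\varphi\cos z$. Write the spectral decomposition as $g=\mathsf t(g)\varphi\cos z+g^\perp$. On $\ker\mathsf t$, the operator $(I-\mathcal T)^{-1}=I+\mathcal T(I-\mathcal T)^{-1}$ is bounded in $Z^3$, uniformly in $\ell$.

### The remainder

**Lemma 10.** *For these $\mathbf u$ and $V$, the expression (2.6) is $O_\alpha(\ell^{1/8})$ in $\mathcal F$.*

*Proof.* We use Lemma 5, (2.1), and $\|F\|_{\mathcal F}\lesssim_\alpha\|\omega QF\|_*\le\ell^{-9/8}\|QF\|_*$. The matrices $M$ and $D\Phi$ do not mix the first component with the others. All bounds below allow constants depending on $\alpha$. There are five types of terms.

(i) *Terms $\nu g\,\partial_ju$, with $g$ bounded in $Z^1$ and not mixing the first component with the others.* Split $g$ at frequency $1/\ell$. The low part is $O(\ell^{-5/8})$ in $\mathbb A^{9/8}$, so by (3.1) it contributes $\ell^{3-5/8-2}$. The high part is $O(\ell^{1/2})$ in $\mathbb A$, so it contributes $\ell^{-9/8+3+1/2-2}$. Both equal $\ell^{3/8}$.

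(ii) *Terms $\nu gu$, with $g$ bounded in $Z^0$.* These contribute $\ell^{-9/8+3-1/2-1}=\ell^{3/8}$.

(iii) *The terms $\nu\bar V_1\partial_xu$ and $\nu\bar V_3\partial_zu$.* The inequality $\|\hat g\|_{L^1}^2\lesssim\|g\|_{L^2}\|g\|_{H^1}$ on $\mathbb R$ gives

$$
\|\bar Vg\|_*\lesssim\|V\|_{\mathcal W}\|g\|_{Y^0}^{1/2}\|g\|_{Y^1}^{1/2}.
$$

Since $Q$ commutes with $\bar V$, these terms contribute $\ell^{-9/8+3-1/2-5/4}=\ell^{1/8}$.

(iv) *The terms $\nu V_1^\sharp\partial_xu$ and $\nu(u\cdot\nabla V_1)e_1$.* Write

$$
u\cdot\nabla V_1=u_2\partial_sV_1+\partial_z(u_3V_1^\sharp)-V_1^\sharp\partial_zu_3,
$$

and use $Q_{11}|b|\le a+\nu^2|\zeta|$ on the middle term. Since $\|V_1^\sharp\|_{\mathbb A}\lesssim\ell^{-1/2}$ and $\|\nabla V_1\|_{\mathbb A}\lesssim\ell^{-1}$, the contribution is $\ell^{3/8}$.

(v) *The quadratic term.* In components 2 and 3, the derivative $\partial_s$ is multiplied by $u_2$, so the $*$-norm is $O(\ell^{-2}|\log\ell|)$. Write component 1 as $\operatorname{div}(uu_1/J)$ and treat $\partial_z$ as in (iv). This gives the same bound after applying $Q$. The contribution is $\ell^{7/2-9/8-2}|\log\ell|=\ell^{3/8}|\log\ell|$. ∎

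### The fixed point

Fix a small constant $\theta>0$, independent of $\alpha$ and $\nu$. We treat $\mathcal E\in\mathcal F$ as an unknown, together with $\tau,c\in\mathbb C$ and $\eta^\perp\in\ker\mathsf t$, in the region

$$
|\tau-\delta|<\theta\delta,\qquad|c-1|<\theta,\qquad\|\eta^\perp\|_{Z^3}<\theta^2\delta,\qquad\|\mathcal E\|_{\mathcal F}<\ell^{1/16}. \tag{5.3}
$$

Put $\eta^\sharp=\tau\varphi\cos z+\eta^\perp$ and

$$
\mathbf u=(I-\mathcal{RP})^{-1}\mathcal{RE}+\sum_{n\ \mathrm{long}}c_n\tilde{\mathbf h}_n,\qquad c_1=c .
$$

By Proposition 4, this solves (2.5) provided that

$$
\kappa_nc_n=\Lambda_n(\mathcal P\mathbf u+\mathcal E)\quad\text{for every long }n. \tag{5.4}
$$

For $n\ge2$ we have $|\kappa_n-\Lambda_n\mathcal P\tilde{\mathbf h}_n|\ge\delta^2/2$. Indeed, $\kappa_n=\frac98n\delta^2$; the first part of Proposition 7 covers all $n$ above an absolute constant, and the second part covers the rest. So (5.4) for $n\ge2$ determines $c_n=O_\alpha(\ell^{1/16})$.

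Thus $\mathbf u=c\tilde{\mathbf h}_1+O_\alpha(\ell^{1/16})$, and $V$ and $\eta^{\rm new}$ are defined as above. Define new values of the unknowns by

$$
\begin{aligned}\tau'&=\tau+\frac4{9\delta}\Big(\kappa_1-\frac1c\Lambda_1(\mathcal P\mathbf u+\mathcal E)\Big),\\ c'&=c-\frac{\mathsf t(\eta^{\rm new}-\eta^\sharp)}{2\tau},\\ (\eta^\perp)'&=\eta^\perp+(I-\mathcal T)^{-1}(\eta^{\rm new}-\eta^\sharp)^\perp,\end{aligned}
$$

and let $\mathcal E'$ be the expression (2.6). Proposition 7, (5.2) and Lemma 10 give

$$
\tau'-\delta=-\frac{(\tau-\delta)^2}{2\delta}+O(\theta^2\delta)+o(\delta),\qquad c'-1=-\frac{(c-1)^2}2+o(1),
$$

$$
\|(\eta^\perp)'\|_{Z^3}=O(\theta^3\delta)+o(\delta),\qquad\|\mathcal E'\|_{\mathcal F}=O_\alpha(\ell^{1/8}).
$$

Regard (5.3) as the unit ball of a complex Banach space. Choose $\theta$, then $\alpha$, then $\nu$ small. Our map then sends this ball into the ball of radius $1/8$.

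The map is holomorphic, being built from bounded multilinear maps, Neumann series and uniform contractions. By Cauchy's estimate, its derivative has norm at most $1/4$ on the ball of radius $1/2$. It therefore has a unique fixed point there. The map preserves real data, so the fixed point is real.

At the fixed point, (2.3)–(2.6) hold, so (2.2) solves (1.2). We have

$$
(U-ye_1)\circ\Phi=-\eta e_1+\nu V+\varepsilon Mu .
$$

This gives the $L^\infty$ bound of Theorem 2 with error $O(\theta\delta)$. The norms control $u\in H^2$, $\nabla V\in H^1$ and $\nabla\eta\in H^3$, and (2.5) gives $s\partial_xu\in L^2$. Since $\eta$ is bounded, the remaining assertions follow. ∎

## 6. Adding the walls

Fix one solution from Theorem 2, with $\theta_0$ small. From now on $\alpha$ and $\nu$ are fixed, and constants may depend on them.

For $1\le d\le\infty$, let $E_d$ be the space of real, odd, divergence-free $H^1_0$ fields on $\{|y|<d\}$ with horizontal frequencies in $\Gamma\setminus\{0\}$. Extension by zero embeds $E_d$ in $E_\infty$. Put $r_v=\overline{v_2(v_1,0,v_3)}$ and

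$$
\mathsf m_d(v)=\frac1\nu\int_0^yr_v-\frac y{\nu d}\int_0^dr_v\qquad(|y|\le d).
$$

Extend this by zero, and omit the last term if $d=\infty$. Define

$$
\Psi_d(v)=y\partial_xv+v_2e_1-\nu\Delta v+v\cdot\nabla v+\mathsf m_d(v)\cdot\nabla v+v_2\,\mathsf m_d(v)' .
$$

If $d<\infty$ and $\Psi_d(v)=0$ in $E_d^*$, then $ye_1+\mathsf m_d(v)+v$ solves (1.2) in $|y|<d$ with periodic pressure, and it equals $\pm de_1$ on the walls. Indeed, $\mathsf m_d$ solves the horizontally averaged equation, and even test fields contribute nothing by parity. The solution is smooth by standard regularity theory.

Since $\|\mathsf m_d(v)\|_{W^{1,\infty}}\lesssim\|v\|_{H^1}^2$, the nonlinear terms are bounded multilinear maps into $E_\infty^*$, uniformly in $d$.

Let $v_*\in E_\infty$ be the solution of Theorem 2 minus its horizontal average. Integrating the averaged equation shows that this average is $ye_1+\mathsf m_\infty(v_*)$. Hence $\Psi_\infty(v_*)=0$.

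Let $\chi_0\in C_c^\infty(-1,1)$ be even and equal to $1$ near $0$. If $v\in E_\infty$, then

$$
v^{(d)}=\operatorname{curl}\big(\chi_0(y/d)(-\Delta)^{-1}\operatorname{curl}v\big)\in E_d \tag{6.1}
$$

tends to $v$ in $H^1$, because the horizontal frequencies are bounded away from zero. If $y\partial_xv\in L^2$, then also $y\partial_xv^{(d)}\to y\partial_xv$ in $L^2$.

**Lemma 11.** *If $w\in E_\infty$ and $\langle D\Psi_\infty(v_*)v,w\rangle=0$ for all compactly supported $v\in E_\infty$, then $w=0$.*

*Proof.* Let $F$ be smooth, real, odd and compactly supported, with $\bar F=0$. Let $\Phi_0,J_0$ belong to our solution. Repeat Section 5 with $f=tJ_0\,F\circ\Phi_0$.

This $f$ lies in $H^2$, so $\|f\|_*<\infty$. Its horizontal average is odd and compactly supported, and so is the derivative of a compactly supported function. For small complex $t$, the fixed point map is therefore still defined, holomorphic, and a uniform contraction. Its fixed point is holomorphic in $t$.

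For real $t$ we obtain solutions $U_t$ with force $tF_t$, where $F_t\to F$ in $L^2$ with uniformly bounded supports. Put $v_t=U_t-\bar U_t$. The function $\eta_t$ is Lipschitz in $t$ with values in $W^{1,\infty}$, and $\nabla(U_t-ye_1)\circ\Phi_t$ is Lipschitz with values in $H^1$. Hence $\|v_t-v_*\|_{H^1}=O(t)$.

The averaged equation gives $\bar U_t=ye_1+\mathsf m_\infty(v_t)+o(t)$ in $W^{1,\infty}$, where $o(t)$ now refers to $t\to0$. Consequently

$$
D\Psi_\infty(v_*)(v_t-v_*)=tF+o(t)\quad\text{in }E_\infty^* .
$$

By (6.1), the hypothesis extends to $v=v_t-v_*$. Thus $\int F\cdot w=0$ for all such $F$, and $w=0$. ∎

To fit a given box, we must also vary the lattice. Let $\Gamma'$ be generated by $(\alpha',\beta')$ and $(0,k')$, with $(\alpha',\beta',k')$ near $(\alpha,\alpha,1)$. Define the linear map $L(x,y,z)=(\tilde x,y,\tilde z)$ by $\alpha(\tilde x+\tilde z)=\alpha'x+\beta'z$ and $\tilde z=k'z$.

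The map $v\mapsto L^{-1}v\circ L$ identifies the spaces $E_d$ for $\Gamma$ and $\Gamma'$. Under this identification, $y\partial_x$ is multiplied by a constant. The other constant coefficients in the weak form of $\Psi_d$ depend continuously on $(\alpha',\beta',k')$.

**Proposition 12.** *Let $d_j\to\infty$ and $(\alpha_j,\beta_j,k_j)\to(\alpha,\alpha,1)$, and let $\Psi_j$ be the corresponding maps. For large $j$, $\Psi_j$ has a zero in $E_{d_j}$, and these zeros converge to $v_*$ in $H^1$.*

*Proof.* Put $v_j=v_*^{(d_j)}$. For compactly supported $v$, the difference $\mathsf m_d(v)-\mathsf m_\infty(v)$ is $O(1/d)$ in $W^{1,\infty}$ on the support of $v$. By approximation and (6.1), $\Psi_j(v_j)\to0$ in $E_{d_j}^*$.

The second derivatives of $\Psi_j$ are uniformly bounded on bounded sets. By the contraction principle, it suffices to bound $D\Psi_j(v_j)^{-1}$ uniformly. Each $D\Psi_j(v_j)$ is a compact perturbation of the Stokes operator, so it suffices to bound its adjoint uniformly from below.

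With $\mathsf m_j=\mathsf m_{d_j}(v_j)$, write

$$
D\Psi_j(v_j)v=(ye_1+\mathsf m_j)\cdot\nabla v+v_2e_1-\nu\Delta v+\mathcal K_jv .
$$

Approximating $v_*$ by smooth compactly supported fields shows that $\mathcal K_j:E_\infty\to E_\infty^*$ converges in norm to a compact operator.

Suppose the lower bound fails. Along a subsequence there are $w_j\in E_{d_j}$ with $\|w_j\|_{H^1}=1$ and $D\Psi_j(v_j)^*w_j\to0$. By Lemma 11, $w_j\rightharpoonup0$, so $\mathcal K_j^*w_j\to0$. Therefore

$$
-(ye_1+\mathsf m_j)\cdot\nabla w_j+w_{j,1}e_2-\nu\Delta w_j\to0\quad\text{in }E_{d_j}^* . \tag{6.2}
$$

We claim that $w_{j,1}\to0$ in $L^2$. For the $x$-average, this follows by testing (6.2) with $[w_{j,1}]e_1$. High horizontal modes are uniformly small in $L^2$, by the $H^1$ bound. It remains to treat one fixed mode with $n\ne0$.

Let $\Omega_j(y)$ be this mode of $\operatorname{curl}w_j$. It tends weakly to zero in $L^2(\mathbb R)$. Taking the curl of (6.2) shows that $y\Omega_j$ is bounded in $H^{-2}(-d_j,d_j)$. Given a large $\rho$ and a small $\gamma$, use cutoffs to split a unit test function in $H^2(\mathbb R)$ into three parts.

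- The part supported in $|y|\le2\rho$ has pairing with $\Omega_j$ tending uniformly to zero, by compactness.
- The part supported in $|y|\ge d_j-2\gamma$ has pairing $O(\gamma^{1/2})$, since $\Omega_j$ vanishes for $|y|>d_j$.
- The remaining part has pairing $O_\gamma(1/\rho)$, as we see by dividing it by $y$.

Thus $\Omega_j\to0$ in $H^{-2}(\mathbb R)$. By the Biot–Savart law, this mode of $w_j$ tends to zero in $H^{-1}$, and hence in $L^2$ by interpolation. This proves the claim.

Finally, test (6.2) with $w_j$. The transport term is skew, so $\nu\|\nabla w_j\|_{L^2}^2+\int w_{j,1}w_{j,2}\to0$. By the claim and the horizontal Poincaré inequality, this contradicts $\|w_j\|_{H^1}=1$. ∎

### Proof of Theorem 1

Proposition 12 holds for every sequence. So there are $d_0$ and a neighbourhood $\mathcal N$ of $(\alpha,\alpha,1)$ such that, for $d\ge d_0$ and $(\alpha',\beta',k')\in\mathcal N$, there is a solution $ye_1+\mathsf m_d(v)+v$ in $|y|<d$ with $v$ as close to $v_*$ as we wish.

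Given a large $\mathrm{Re}$, put $d=(\nu\,\mathrm{Re})^{1/2}$ and

$$
U(X)=ye_1+d^{-1}\big(\mathsf m_d(v)+v\big)(dX).
$$

This solves the equations in (1.1), since $\nu/d^2=1/\mathrm{Re}$. It has the required periods if

$$
d\alpha'\in\frac{2\pi}{L_x}\mathbb Z,\qquad d\beta',\ dk'\in\frac{2\pi}{L_z}\mathbb Z .
$$

At least $cd^3$ triples in $\mathcal N$ satisfy these conditions.

The function $\mathsf m_d(v)$ is uniformly bounded, and its derivative is uniformly bounded in $L^2$. Also $v$ has zero horizontal average and is close to $v_*\ne0$. Rescaling gives

$$
\|U-ye_1\|_{L^2}\lesssim d^{-1},\qquad\|\nabla(U-ye_1)\|_{L^2}\asymp d^{-1/2}.
$$

It remains to distinguish the solutions. The field $v_*$ has a nonzero mode $(n,m)=(0,1)$, by the $L^\infty$ bound in Theorem 2. It also has a nonzero mode with $n=1$, because $\mathbf u=c\tilde{\mathbf h}_1+O_\alpha(\ell^{1/16})$ and $\Phi$ preserves $n$. Both properties persist for $v$, so the horizontal spectrum of $v$ generates $\Gamma'$. If $\mathcal N$ is small, different triples give different lattices. Translations preserve the spectrum, so no two of these solutions are translates of each other. ∎
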